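\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sP}{\mathsf{P}}
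\newcommand{\sW}{\mathsf{W}}
\newcommand{\tD}{\widetilde{\Delta}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RH}{RH}

\title[Affine Toda systems and the multiplicative universal centralizer]{Affine Toda systems and the multiplicative universal centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A complex semisimple group $G$ determines a completion $\cM_G^\circ$ of the periodic Toda lattice, as well as a multiplicative universal centralizer $\cZ_G$. Jin and Yun have conjectured that these varieties are hyperk\"ahler rotations of one another, and that the perverse filtration on the cohomology of the first equals the weight filtration on the cohomology of the second.

We prove both conjectures for every $G$. The main step is to degenerate $\cM_G^\circ$ into non-periodic Toda systems, whose level sets are regular centralizers. We also show that the hyperk\"ahler metric is complete, and we compute the two filtrations explicitly.
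\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation and context}
Kostant \cite{KostantSolution} realizes each level set of the non-periodic Toda lattice as an open subset of the centralizer of a regular element. Crooks \cite{Crooks} assembles these realizations into an open embedding, defined on a dense part of the Toda lattice and taking values in the universal centralizer. Questions about Toda level sets thereby become questions about commutative algebraic groups. We apply this principle to an open problem about the \textit{periodic} Toda lattice.

Let $G$ be a connected complex semisimple group of rank $r$, with universal cover $G^{\mathrm{sc}}$. Jin and Yun \cite{JY} complete the periodic Toda lattice of $G$ to a moduli space $\cM_G$ of wild Higgs bundles on $\PP^1$, called the \textit{affine Toda system}. Its neutral component $\cM_G^\circ$ is a smooth symplectic variety with a proper Hitchin map $f:\cM_G^\circ\to\CC^r$, and $f$ induces a perverse filtration $\sP_\bullet$ on cohomology. They compare $\cM_G^\circ$ with the \textit{multiplicative universal centralizer}
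\begin{equation}\label{eq:Z}
\cZ_G:=\{(g,x)\in G\times\Sigma: gxg^{-1}=x\},
\end{equation}
where $\Sigma\subseteq G^{\mathrm{sc}}$ is a Steinberg section. This smooth affine variety goes back to Lusztig \cite{Lusztig} (see also \cite{BFM}), and is denoted $J^G_{G^{\mathrm{sc}}}$ in \cite{JY}. Its cohomology carries a weight filtration $\sW_\bullet$. Jin and Yun compute the Betti numbers of $\cM_G^\circ$ and observe a resemblance to Lusztig's point count for $\cZ_G$. This leads them to conjecture that $\cZ_G$ is a hyperk\"ahler rotation of $\cM_G^\circ$, and that $\sP_k=\sW_{2k}$ under the resulting identification of cohomology groups \cite[Conjecture 1.2.5]{JY}.

The second assertion is a wild analogue of the $P=W$ conjecture of de Cataldo--Hausel--Migliorini \cite{dCHM}. For $\mathrm{GL}_n$ and a compact curve without punctures, that conjecture is a theorem of Maulik--Shen \cite{MaulikShen} and Hausel--Mellit--Minets--Schiffmann \cite{HMMS}; see \cite{Su} for recent work on reductive groups. In the wild setting, Szab\'o \cite{Szabo} proves $P=W$ for the Painlev\'e surfaces, one of which is $\cM^\circ_{\mathrm{PGL}_2}$. The first assertion is modelled on the wild non-abelian Hodge theory of Biquard--Boalch \cite{BiquardBoalch}, which is written for $\mathrm{GL}_n$.

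\subsection{Outline of results}
Suppose for a moment that $G$ is simple, with maximal torus $T$. Let $\alpha_1,\ldots,\alpha_r$ be the simple roots, let $\alpha_0$ be the lowest root, and set $\tD:=\{0,\ldots,r\}$. Define
\begin{equation}\label{eq:Xi}
\Xi_G:=\Big\{m\in(\CC/\ZZ)^{\tD}:\sum_{i\in\tD}m_i\alpha_i\in X^*(T)\Big\},\qquad n(m):=\#\{i\in\tD:m_i=0\}-1.
\end{equation}
Only finitely many $m\in\Xi_G$ satisfy $n(m)\geq0$. Our main result settles both parts of the Jin--Yun conjecture.

\begin{theorem}\label{thm:main}
Let $G$ be a connected complex semisimple group of rank $r$.
\begin{itemize}
\item[(i)] There is a complete hyperk\"ahler metric on $\cM_G^\circ$ whose first complex structure $I_1$ is the given one, together with a biholomorphism $\RH:(\cM_G^\circ,I_2)\to\cZ_G$.
\item[(ii)] For all $k$, we have
$$\sP_kH^*(\cM_G^\circ,\QQ)=\RH^*\big(\sW_{2k}H^*(\cZ_G,\QQ)\big)=\RH^*\big(\sW_{2k+1}H^*(\cZ_G,\QQ)\big).$$
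\item[(iii)] If $G$ is simple, then
$$\sum_{k,d}\dim\big(\Gr^{\sP}_kH^d(\cM_G^\circ,\QQ)\big)\,\mathsf{q}^k\mathsf{t}^d=\sum_{m\in\Xi_G,\ n(m)\geq0}(\mathsf{q}\mathsf{t}^2)^{r-n(m)}\sum_{j=0}^{n(m)}(\mathsf{q}\mathsf{t})^{2j}.$$
\end{itemize}
\end{theorem}

For $G$ adjoint and $\mathsf{q}=1$, part (iii) recovers the Poincar\'e polynomial in \cite[Section 1.2.4]{JY}.

The proof of (ii) runs as follows. The centre of $G^{\mathrm{sc}}$ and the \textit{Dehn twist} $(g,x)\mapsto(xg,x)$ act on $H^*(\cZ_{G^{\mathrm{sc}}})$, and each joint eigenspace has dimension at most one in each degree (Proposition \ref{prop:Betti}). On the Toda side, the Dehn twist is the monodromy obtained when the coupling constant $q$ circles the origin (Proposition \ref{prop:twist}). At $q=0$ the periodic lattice breaks into non-periodic ones. We identify the level sets of these with regular centralizers (Proposition \ref{prop:level}), in the manner of \cite{KostantSolution,Crooks}. This confines each eigenspace to a small subvariety of the Hitchin base and so bounds its perversity (Proposition \ref{prop:bound}). The relative hard Lefschetz theorem then determines $\sP_\bullet$.

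We prove (i) directly, within the framework of Hitchin \cite{Hitchin} and Biquard--Boalch \cite{BiquardBoalch}. The fact that a Coxeter element fixes no non-zero vector yields a uniform estimate, which reduces the existence of harmonic metrics to Gr\"onwall's inequality.

\subsection{Organization}
Section \ref{sec:notation} fixes the Lie-theoretic data. Section \ref{sec:Z} computes the weight filtration of $\cZ_G$, and Section \ref{sec:M} bounds the perverse filtration of $\cM_G$. The hyperk\"ahler structure is constructed in Section \ref{sec:HK}. Section \ref{sec:proof} combines these ingredients to prove Theorem \ref{thm:main}.

\section{Notation and conventions}\label{sec:notation}
Cohomology has complex coefficients unless we indicate otherwise, and ``eigenspace'' means generalized eigenspace. We write $G_x$ for a centralizer, $Z(L)$ for the centre of a group $L$, and $L^0$ for its identity component.

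Until Section \ref{subsec:proof}, the group $G$ is simple and simply connected. Let $Z$ be its centre, $W$ its Weyl group, and $h$ its Coxeter number. Define positive integers $a_i$ by $\sum_{i\in\tD}a_i\alpha_i=0$ and $a_0=1$, so that $\sum a_i=h$. The affine Weyl group $\Waff$ acts on the real span $\ft_\RR$ of the coroots. The closed fundamental alcove meets each orbit exactly once, and its walls are $\{\alpha_i=0\}$ for $i\neq0$ and $\{\alpha_0=-1\}$.

Choose a maximal compact subgroup $K\subseteq G$ with maximal torus $K\cap T$, and let $\dagger$ be the conjugate-linear map on $\fg$ that equals $-1$ on $\fk$. Identify $\ft$ with $\ft^*$ by the Killing form, and choose $e_i\in\fg_{\alpha_i}$ with $[e_i,e_i^\dagger]=\alpha_i$. Set
$$\omega:=e^{2\pi\ii/h},\qquad\kappa:=\exp(2\pi\ii\rho^\vee/h)\in T,\qquad E:=\sum_{i\in\tD}\sqrt{a_i}\,e_i,$$
where $\rho^\vee$ is the half-sum of the positive coroots. Then $[E,E^\dagger]=0$ and $G_\kappa=T$, while the $\omega$-eigenspace of $\Ad_\kappa$ is $\fg_1:=\bigoplus_{i\in\tD}\CC e_i\cong\CC^{\tD}$. By \cite{Kostant59}, $E$ is regular semisimple and $\kappa$ acts on the Cartan subalgebra $\fa:=\fg_E$ as a Coxeter element. In particular,
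\begin{equation}\label{eq:nofixed}
\fa^{\kappa}=0.
\end{equation}
Fix homogeneous generators $p_1,\ldots,p_r$ of $\CC[\fg]^G$ with $\deg p_r=h$ and $\deg p_i<h$ for $i<r$. We normalize $p_r$ so that $p_r(\sum c_ie_i)=\prod c_i^{a_i}$.

Given $J\subsetneq\tD$, let $L_J\subseteq G$ be the connected reductive subgroup with maximal torus $T$ and simple roots $\alpha_j$, $j\in J$. Write $\Xi:=\Xi_G$ and $J(m):=\{i\in\tD:m_i\neq0\}$, so that $n(m)=r-\#J(m)$. If $J(m)\subseteq J$, then $\sum_{j\in J}m_j\alpha_j$ restricts to a well-defined character $\chi_m$ of $Z(L_J)=\bigcap_{j\in J}\ker\alpha_j$. Finally, set $\Gamma:=Z\times\ZZ$ and
$$\varepsilon_m:\Gamma\to\CC^\times,\qquad(\zeta,k)\mapsto\Big(\sum_im_i\alpha_i\Big)(\zeta)\,e^{-2\pi\ii km_0},\qquad m\in\Xi.$$

\begin{lemma}\label{lem:characters}
Let $J\subsetneq\tD$.
\begin{itemize}
\item[(i)] The map $m\mapsto\varepsilon_m$ is a bijection $\Xi\to\Hom(\Gamma,\CC^\times)$.
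\item[(ii)] The map $m\mapsto\chi_m$ is a bijection from $\{m\in\Xi:J(m)\subseteq J\}$ to the set of characters of $\pi_0Z(L_J)$.
\item[(iii)] Suppose that $v$ belongs to the closed alcove and lies on precisely the walls indexed by $J$. Then $y:=\exp(2\pi\ii v)$ satisfies $G_y=L_J$, and $\chi_m(\zeta y^k)=\varepsilon_m(\zeta,k)$ whenever $J(m)\subseteq J$.
\end{itemize}
\end{lemma}

\begin{proof}
A character of $Z$ is a weight modulo the root lattice. Given such a class and $m_0$, one solves uniquely for $m_1,\ldots,m_r\in\CC/\ZZ$. This proves (i). The characters of $\pi_0Z(L_J)$ form the torsion subgroup of $X^*(T)/\sum_{j\in J}\ZZ\alpha_j$, which gives (ii). The first assertion in (iii) is the standard description of semisimple centralizers in a simply connected group. The second follows from the equations of the walls.
\end{proof}

\section{The multiplicative universal centralizer}\label{sec:Z}
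This section computes $H^*(\cZ_G)$ as a filtered representation of $\Gamma$. Section \ref{subsec:Zlevel} finds the level sets on whose homology a given character of $\Gamma$ occurs (Lemma \ref{lem:Y}), and Section \ref{subsec:weights} feeds the answer into a Leray spectral sequence (Proposition \ref{prop:Betti}). A different approach to the additive universal centralizer of an adjoint group appears in \cite{Jin}.

\subsection{Level sets}\label{subsec:Zlevel}
Let $U$ and $U^-$ be the unipotent radicals of two opposite Borel subgroups. Let $\dot w$ represent a product of all the corresponding simple reflections, each taken once. Steinberg \cite{Steinberg} proves that
\begin{equation}\label{eq:Steinberg}
\Sigma:=\dot w\,(U\cap\dot w^{-1}U^-\dot w)
\end{equation}
consists of regular elements and maps isomorphically onto $T/W$. The projection $F:\cZ_G\to\Sigma\cong T/W$ is a smooth commutative group scheme of relative dimension $r$, independent of the choices up to isomorphism. Its fibre over the image of $y\in T$ is the product of $Z(G_y)$ and a vector group.

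Let $(\zeta,k)\in\Gamma$ act on $\cZ_G$ by $(g,x)\mapsto(\zeta x^kg,x)$. The homology of the above fibre is $\CC[\pi_0Z(G_y)]\otimes\bigwedge^*\Lie Z(G_y)$, and $\Gamma$ acts on it through the homomorphism
\begin{equation}\label{eq:pi0}
\Gamma\to\pi_0Z(G_y),\qquad(\zeta,k)\mapsto\zeta y^k.
\end{equation}
If $y=\exp(2\pi\ii(v+\ii v'))$ with $v,v'\in\ft_\RR$, then $G_y$ and \eqref{eq:pi0} are unchanged when $v+\ii v'$ is replaced with the real point $v+\delta v'$, for small $\delta>0$. Lemma \ref{lem:characters} therefore shows that the dual of \eqref{eq:pi0} is injective, so that \eqref{eq:pi0} is surjective for all $y\in T$.

Call $y$ \textit{$m$-admissible} if $\varepsilon_m$ factors through \eqref{eq:pi0}. This condition is $W$-invariant. The $\varepsilon_m$-eigenspace in the homology of the fibre is $\bigwedge^*\Lie Z(G_y)$ if $y$ is $m$-admissible, and is zero otherwise. By Lemma \ref{lem:characters}, there are no $m$-admissible points if $n(m)=-1$.

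\begin{lemma}\label{lem:Y}
Suppose that $n:=n(m)\geq0$. Set $L:=L_{J(m)}$ and $\fz:=\Lie Z(L)$, so that $\dim\fz=n$. There exist a component $Y$ of $Z(L)$ and a subgroup $W_m\subseteq W$ preserving $Y$ and $Z(L)$, such that the following hold.
\begin{itemize}
\item[(i)] The set of $m$-admissible points is $W\cdot Y$, and $W$-conjugate points of $Y$ are $W_m$-conjugate.
\item[(ii)] If $n>0$, then $W_m$ acts on $\fz$ through an irreducible real reflection group.
\item[(iii)] The $W_m$-stabilizer of $y\in Y$ acts on $\fz$ through a reflection group with fixed space $\Lie Z(G_y)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi$ be the closed face of the alcove cut out by the walls in $J(m)$. It is an $n$-simplex. Let $V$ be its affine span, $N\subseteq\Waff$ the stabilizer of $V$, and $W_m$ the image of $N$ in $W$. Set $Y:=\exp(2\pi\ii V_\CC)$. The group $W_m$ preserves $Y$, and hence also the centralizer $L$ of a generic point of $Y$.

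Every $y\in Y$ is $m$-admissible, as one sees by restricting $\chi_m$ to $Z(G_y)\subseteq Z(L)$. On the other hand, Lemma \ref{lem:characters} shows that $v\in\ft_\RR$ has $m$-admissible exponential if and only if $v\in\Waff\cdot\Pi$. It follows that $V$ is tiled by the $N$-translates of $\Pi$. Since $\Pi$ meets each $\Waff$-orbit at most once, $\Waff$-conjugate points of $V$ are $N$-conjugate. For the same reason, an element of $N$ that preserves $\Pi$ acts trivially on $V$, and one that carries $\Pi$ to an adjacent tile acts as the reflection in the common facet. Thus $N$ acts on $V$ through an affine reflection group with chamber $\Pi$. This group is irreducible because $\Pi$ is a simplex \cite[Ch.~V, \S3]{Bourbaki}, which proves (ii). The stabilizer of a point of $V$ acts through a reflection group, whose fixed locus is the span of the smallest face containing that point. We obtain (i) and (iii) for real points.

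For a complex point $v+\ii v'$, apply the above to $v+\delta v'$ with $\delta>0$ small. The two points have the same stabilizer in $\Waff$, and one lies in a given translate of $V_\CC$ if and only if the other does. This gives (i) and (iii) in general.
\end{proof}

\subsection{The weight filtration}\label{subsec:weights}

\begin{proposition}\label{prop:Betti}
Let $m\in\Xi$, and set $n:=n(m)$ and $k:=r-n$. For $0\leq j\leq n$, the $\varepsilon_m$-eigenspace in $H^{2k+2j}(\cZ_G)$ is one-dimensional and has weight $2k+4j$. The $\varepsilon_m$-eigenspace vanishes in all other degrees.
\end{proposition}

\begin{proof}
The sheaf $\mathcal{H}_j:=R^{2r-j}F_!\CC(r)$ has the $j^{\text{th}}$ homology groups of the fibres as its stalks. Let $\mathcal{H}_{j,m}$ be its $\varepsilon_m$-eigensheaf. This vanishes if $n=-1$, so we assume that $n\geq0$ and use the notation of Lemma \ref{lem:Y}.

Suppose that $x\in\Sigma$ and $y\in T$ have the same image in $T/W$. There is a unique Borel subgroup that contains $x$ and in whose abelianization $x$ becomes $y$, and this subgroup contains $G_x$. We thereby obtain a $W$-equivariant morphism $\cZ_G\times_{T/W}T\to T$, which projects the fibre over $y$ onto $Z(G_y)$. Over $Y$ it takes values in $Z(L)$. Write $\pi:Y\to T/W$ for the natural finite map, and pass to fibrewise homology. We get a morphism from $\mathcal{H}_j$ to the $W_m$-invariant part of $\pi_*\CC_Y\otimes H_j(Z(L))$. The group $W_m$ acts trivially on $\pi_0Z(L)$, since the latter is generated by $Z$ and $Y$. Taking $\varepsilon_m$-eigensheaves therefore gives
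$$\mathcal{H}_{j,m}\longrightarrow\big(\pi_*\CC_Y\otimes\textstyle\bigwedge^j\fz\big)^{W_m}.$$
The invariants of a reflection group in an exterior algebra form the exterior algebra of its fixed space. Parts (i) and (iii) of Lemma \ref{lem:Y} thus imply that our morphism is an isomorphism on every stalk. It follows that
$$H_c^{2n-i}(T/W,\mathcal{H}_{j,m})\cong\big(H_c^{2n-i}(Y)\otimes\textstyle\bigwedge^j\fz\big)^{W_m}\cong\big(\bigwedge^i\fz\otimes\bigwedge^j\fz\big)^{W_m}.$$
The exterior powers of an irreducible real reflection representation are irreducible, self-dual, and pairwise non-isomorphic (Steinberg; see \cite[Ch.~V, \S2, Exercise 3]{Bourbaki}). The right hand side is therefore a line if $0\leq i=j\leq n$, and is zero otherwise. These lines have the distinct even total degrees $2r+2n-2j$, so the $\varepsilon_m$-part of the Leray spectral sequence for $H_c^*(\cZ_G)$ degenerates.

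The spectral sequence and our morphism respect weights, because the ordinary truncation functors lift to mixed Hodge modules \cite[4.6]{Saito}. Now $H_c^{2n-j}(Y)$ has weight $2n-2j$, and $H_j(Z(L))(-r)$ has weight $2r-2j$. Our line in $H_c^{2r+2n-2j}(\cZ_G)$ thus has weight $2r+2n-4j$. The proposition follows from Poincar\'e duality and the identity $n(-m)=n(m)$.
\end{proof}

\section{The affine Toda system}\label{sec:M}
Section \ref{subsec:basics} recalls the definition of $\cM_G$, and Section \ref{subsec:degeneration} places it in a proper family. The level sets in the special fibre are described in Section \ref{subsec:level}. Section \ref{subsec:bound} extracts a bound on the perverse filtration from this description.

\subsection{The basics}\label{subsec:basics}
Let $t$ be a coordinate on $\PP^1$. Let $\mathbf{I}_0\subseteq G[[t]]$ and $\mathbf{I}_\infty\subseteq G[[t^{-1}]]$ be the standard opposite Iwahori subgroups, with pro-unipotent radicals $\mathbf{I}_0^+$ and $\mathbf{I}_\infty^+$. Fix a sum $\psi_0$ (resp.\ $\psi_\infty$) of non-zero root vectors, one for each negative (resp.\ positive) affine simple root. The space $\cM_G$ of \cite{JY} classifies $G$-bundles on $\PP^1$ with $\mathbf{I}_0^+$- and $\mathbf{I}_\infty^+$-level structures, together with a Higgs field $\Phi\,dt/t$ that is regular on $\CC^\times$ and satisfies
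$$\Phi\in\psi_0+\Lie\mathbf{I}_0\ \text{ at }0,\qquad\Phi\in\psi_\infty+\Lie\mathbf{I}_\infty\ \text{ at }\infty.$$

It is convenient to substitute $t=z^h$ and conjugate by $z^{\rho^\vee}$. Call a $G$- or $\fg$-valued function $\xi$ \textit{twisted} if $\xi(\omega z)=\kappa\xi(z)\kappa^{-1}$. The loop group becomes the group of twisted loops, with affine simple root vectors $ze_i$. The subgroups $\mathbf{I}_0$ and $\mathbf{I}_0^+$ consist of the twisted loops that are regular at $0$ and equal to $1$ at $0$, respectively, and similarly at $\infty$. Bundles with level structures become twisted-equivariant bundles $\mathcal{E}$ on the $z$-sphere, with invariant framings at $0$ and $\infty$ (cf.\ \cite{BalajiSeshadri}). After rescaling $z$ and changing the framings by elements of $T$, the conditions on $\Phi$ read
\begin{equation}\label{eq:poles}
\Phi=z^{-1}E^\dagger+O(1)\ \text{ at }0,\qquad\Phi=\Lambda zE+O(1)\ \text{ at }\infty
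\end{equation}
for some fixed $\Lambda\in\CC^\times$.

Each $p_i(\Phi)$ is a Laurent polynomial in $t$, and the Hitchin map $f:\cM_G\to\CC^r$ records the constant terms. All other coefficients are fixed by \eqref{eq:poles}. By \cite[Section 1.2]{JY}, $\cM_G$ is a smooth $2r$-dimensional variety, and $f$ factors through a finite map to the product of $\CC^r$ and a weighted projective space. In particular, $f$ is projective. The perverse filtration is
$$\sP_kH^d(\cM_G):=\mathrm{im}\big(H^d(\CC^r,{}^p\tau_{\leq k+r}Rf_*\CC)\to H^d(\cM_G)\big).$$
Set $\mathcal{P}_k:={}^p\mathcal{H}^{k+r}(Rf_*\CC)$, and let $\eta$ be an $f$-ample class. The decomposition and relative hard Lefschetz theorems \cite{BBD} give
\begin{equation}\label{eq:RHL}
\Gr^{\sP}_kH^d(\cM_G)=H^{d-k-r}(\CC^r,\mathcal{P}_k),\qquad\eta^j:\Gr^{\sP}_{r-j}H^d(\cM_G)\xrightarrow{\ \cong\ }\Gr^{\sP}_{r+j}H^{d+2j}(\cM_G).
\end{equation}

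\subsection{A degeneration}\label{subsec:degeneration}
Define $\widehat{\cM}$ in the same way as $\cM_G$, but require only that $\Phi=zc+O(1)$ at $\infty$ for some $c\in\fg_1$. We obtain a map $c:\widehat{\cM}\to\fg_1$ with $c^{-1}(\Lambda E)=\cM_G$. The torus $T$ acts by changing the framing at $\infty$, and we normalize this action so that $c$ is equivariant. Set
$$\widetilde{\cM}:=\widehat{\cM}/T,\qquad q:=p_r(c)=\prod_ic_i^{a_i},\qquad\widetilde{f}:=(f,q):\widetilde{\cM}\to\CC^r\times\CC.$$
This is an affine analogue of the Hessenberg families that compactify the non-periodic Toda lattice and the universal centralizer \cite{AbeCrooks,Balibanu}. It is also akin to the moduli spaces in \cite{BBAMY}.

\begin{lemma}\label{lem:proper}
The map $c$ is smooth, $\widetilde{\cM}$ is an algebraic space, and $\widetilde{f}$ is proper.
\end{lemma}

\begin{proof}
The condition at $0$ forces $\Phi$ to be generically regular semisimple. An automorphism of $(\mathcal{E},\Phi)$ is therefore generically semisimple, and its image in $T/W$ is constant on $\PP^1$. It is thus trivial if it preserves the framing at $0$. Hence $\widetilde{\cM}$ is an algebraic space.

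The deformations of $\widehat{\cM}$ relative to $c$ are governed by the invariant part of the hypercohomology of
$$\ad\Phi:\ad(\mathcal{E})(-0-\infty)\longrightarrow\ad(\mathcal{E})\otimes\Omega^1(0+\infty).$$
The previous argument shows that $\mathbb{H}^0=0$. The complex is Serre self-dual, so $\mathbb{H}^2=0$ and $c$ is smooth.

For properness, return to the coordinate $t$ and regard $\Phi\,dt/t$ as a Higgs field with values in $\Omega^1(2\cdot0+2\cdot\infty)$. The monodromy of its cameral cover around $t=0$ is a Coxeter element. Hence $\CC^r\times\CC$ lies in the elliptic part of the Hitchin base, where Higgs bundles have no reductions to proper parabolic subgroups. Over that part, the stack of Higgs bundles is a proper Deligne--Mumford stack (\cite[Theorem II.4]{Faltings}; see also \cite[Section 6.1]{Ngo}). To obtain $\widetilde{\cM}$ from it, we first add Borel reductions at $0$ and $\infty$, which is a proper operation. We then impose the closed conditions $\Phi=O(z^{-1})$ at $0$ and $\Phi=O(z)$ at $\infty$. The value of $p_r$ on the leading coefficient at $0$ is $p_r(E^\dagger)\neq0$, so this coefficient is $T$-conjugate to $E^\dagger$. The remaining choice of framing at $0$ is thus a torsor under the finite group $Z$.
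\end{proof}

Let $s\in\CC$ act on $\widehat{\cM}$ by
\begin{equation}\label{eq:scaling}
\Phi(z)\mapsto\lambda\Phi(\lambda z),\qquad\lambda:=e^{\pi\ii s/h}.
\end{equation}
This multiplies $c$ by $\lambda^2$, and it acts on $\CC^r\times\CC$ with the positive weights $\deg p_1,\ldots,\deg p_r,2h$. The group $T\times\CC$ is transitive on $(\CC^\times)^{\tD}\subseteq\fg_1$, and the stabilizer of $\Lambda E$ is
$$\{(\zeta\kappa^{-k},k):\zeta\in Z,\ k\in\ZZ\}\cong\Gamma.$$
Thus $\Gamma$ acts on $\cM_G$ through a finite quotient. The action covers a linear action on $\CC^r$, and so it preserves $\sP_\bullet$. We also have
\begin{equation}\label{eq:suspension}
\widetilde{\cM}\setminus q^{-1}(0)\cong(\CC\times\cM_G)/\Gamma,\qquad[(\CC^\times)^{\tD}/T]\cong[\CC/\Gamma].
\end{equation}

\subsection{Level sets}\label{subsec:level}
The $T$-orbits in $\{c\in\fg_1:p_r(c)=0\}$ are represented by the vectors $e_J:=\sum_{j\in J}e_j$ with $J\subsetneq\tD$, and $e_J$ has stabilizer $Z(L_J)$. The next result says that $c^{-1}(e_J)$ is a completed non-periodic Toda lattice for $L_J$.

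\begin{proposition}\label{prop:level}
There exist a Kostant section $\mathcal{S}_J\subseteq\Lie L_J$ and a map $c^{-1}(e_J)\to\mathcal{S}_J$ whose fibre over each $y$ is a torsor under $(L_J)_y$. On this fibre, $Z(L_J)$ acts by translations and $f$ takes the value $(p_1(y),\ldots,p_r(y))$.
\end{proposition}

\begin{proof}
Take a point of $c^{-1}(e_J)$. By the Birkhoff decomposition, its bundle can be trivialized over $\CC^\times$ so that the level structure at $0$ is standard, while that at $\infty$ is translated by a representative $g$ of some $w\in\Waff$. The Laurent polynomial $\Phi$ has a non-zero component along every negative affine simple root. At the same time, $\Ad_{g^{-1}}\Phi\in ze_J+\Lie\mathbf{I}_\infty$. Hence $w^{-1}$ sends each affine simple root either to a positive root, or to the negative of a simple root indexed by $J$. Let $v$ be a point of the closed alcove lying on precisely the walls in $J$. We have just shown that every affine simple root is non-negative on $wv$. Therefore $wv=v$, i.e.\ $w$ lies in the Weyl group of $L_J$.

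Embed $L_J$ in the loop group by means of the root vectors $ze_j$ and $z^{-1}e_j^\dagger$, $j\in J$. Let $\fb_J^\pm$ be its standard Borel subalgebras and $U_J^\pm$ the associated unipotent groups. The bundles found above are those that become trivial when $\mathbf{I}_0^+$ and $\mathbf{I}_\infty^+$ are enlarged to the parahoric subgroups $\mathbf{P}_0$ and $\mathbf{P}_\infty$ with Levi factor $L_J$. They form the open substack $U_J^+\backslash L_J/U_J^-$.

Write $z^{-1}E^\dagger=\xi_J+\xi'$, where $\xi_J$ collects the terms indexed by $J$. The element $\xi'$ is fixed by $U_J^+$ and lies in the nilpotent radical of $\Lie\mathbf{P}_\infty$. A Higgs field on the bundle given by $g\in L_J$ belongs to
$$(z^{-1}E^\dagger+\Lie\mathbf{I}_0)\cap\Lie\mathbf{P}_\infty=\xi'+\xi_J+\fb_J^+.$$
Writing $\Phi=\xi'+y$, we conclude that
$$c^{-1}(e_J)=\big\{(g,y)\in L_J\times(\xi_J+\fb_J^+):\Ad_{g^{-1}}y\in ze_J+\fb_J^-\big\}\big/(U_J^+\times U_J^-).$$
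Kostant's theorem \cite[Theorem 1.2]{KostantWhittaker} provides Kostant sections $\mathcal{S}_J$ and $\mathcal{S}_J'$ for which the action maps $U_J^+\times\mathcal{S}_J\to\xi_J+\fb_J^+$ and $U_J^-\times\mathcal{S}'_J\to ze_J+\fb_J^-$ are isomorphisms. Hence
$$c^{-1}(e_J)\cong\{(g,y,y')\in L_J\times\mathcal{S}_J\times\mathcal{S}_J':\Ad_gy'=y\}.$$
Each $y\in\mathcal{S}_J$ is conjugate to exactly one $y'\in\mathcal{S}_J'$, so the fibre over $y$ is an $(L_J)_y$-torsor. The group $Z(L_J)$ acts by multiplying $g$.

Finally, grade the loop algebra by giving $ze_i$ degree $0$ for $i\in J$ and degree $1$ for $i\notin J$. Then $y$ has degree $0$, $\xi'$ has degree $-1$, and $t$ has positive degree. The constant term of $p_i(\xi'+y)$ is therefore $p_i(y)$.
\end{proof}

\subsection{A bound on the perverse filtration}\label{subsec:bound}
Let $\cL_m$ be the local system on $(\CC^\times)^{\tD}$ with monodromy $e^{2\pi\ii m_i}$ around $\{c_i=0\}$. It is $T$-equivariant precisely when $m\in\Xi$. By \eqref{eq:suspension}, the local systems $\cL_m$ with $m\in\Xi$ correspond bijectively to the characters of $\Gamma$. Pull $\cL_m$ back to $\widetilde{\cM}\setminus q^{-1}(0)$, and set
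$$\cK_m:=R\widetilde{f}_*\cL_m\in D^b_c(\CC^r\times\CC^\times).$$
Put $q_0:=p_r(\Lambda E)$. By \eqref{eq:suspension}, there is a bijection $m\mapsto\varepsilon'_m$ from $\Xi$ to $\Hom(\Gamma,\CC^\times)$ with the following property. The restriction of $\cK_m$ to $\CC^r\times\{q_0\}$ is the summand of $Rf_*\CC$ on which $Z$ acts by $\varepsilon_m'$, and the part of its cohomology with unipotent monodromy in $q$ is the $\varepsilon'_m$-eigenspace. We will not need to compare $\varepsilon_m'$ with $\varepsilon_m$.

\begin{proposition}\label{prop:bound}
If the $\varepsilon_m'$-eigenspace in $\Gr_k^{\sP}H^d(\cM_G)$ is non-zero, then $n(m)\geq0$ and $d-k\geq r-n(m)$.
\end{proposition}

\begin{proof}
If $n(m)\geq0$, let $\mathcal{Y}\subseteq\CC^r$ be the image of $\Lie Z(L_{J(m)})$ under $(p_1,\ldots,p_r)$. This is a closed subvariety of dimension $n(m)$. If $n(m)=-1$, set $\mathcal{Y}:=\emptyset$. Let $\jmath$ denote the inclusion of $\{q\neq0\}$ in any of our spaces. We claim that the stalk of $R\jmath_*\cK_m$ at $(u,0)$ vanishes for all $u\notin\mathcal{Y}$.

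Since $\widetilde{f}$ is proper, this stalk is the cohomology of the compact space $\widetilde{f}^{-1}(u,0)$ with coefficients in $R\jmath_*\cL_m$. It suffices to show that compactly supported cohomology vanishes on the intersection of this space with each stratum $c^{-1}(e_J)/Z(L_J)$. Since $c$ is smooth, $R\jmath_*\cL_m$ is pulled back from $[\fg_1/T]$. Its stalk at $e_J$ is the cohomology of the torus $(\CC^\times)^{\tD\setminus J}$ with coefficients in $\cL_m$. This vanishes unless $J(m)\subseteq J$, in which case $Z(L_J)$ acts on it by $\chi_m^{\pm1}$.

Assume that $J(m)\subseteq J$. By Proposition \ref{prop:level}, we must show that $\chi_m^{\pm1}$ does not occur in
\begin{equation}\label{eq:Hc}
H_c^*\big((L_J)_y/Z(L_J)^0\big)
\end{equation}
for any of the finitely many $y\in\mathcal{S}_J$ lying over $u$. After conjugating in $L_J$, we may assume that the semisimple part of $y$ lies in $\ft$ and has $L_J$-centralizer $L_{J'}$ for some $J'\subseteq J$. Since $u\notin\mathcal{Y}$, there exists $j\in J(m)\setminus J'$. Choose $v\in\ft$ with $\alpha_i(v)=\delta_{ij}$ for all $i\in J$. The element $\exp(2\pi\ii v)\in Z(L_J)$ lies in the connected group $Z(L_{J'})^0\subseteq(L_J)_y$, and so it acts trivially on \eqref{eq:Hc}. However, $\chi_m$ takes the value $e^{2\pi\ii m_j}\neq1$ on this element. The claim follows.

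Now let $\Psi^{\mathrm{un}}$ denote unipotent nearby cycles along $q=0$. The restriction of $R\jmath_*\cK_m$ to $\{q=0\}$ is, up to a shift, the cone of a nilpotent endomorphism of $\Psi^{\mathrm{un}}\cK_m$. The claim therefore implies that $\Psi^{\mathrm{un}}\cK_m$ is supported on $\mathcal{Y}$. Set $\mathcal{Q}:={}^p\mathcal{H}^{k+r+1}(\cK_m)[-1]$. Nearby cycles are perverse $t$-exact up to a shift \cite{BBD}, so $\Psi^{\mathrm{un}}\mathcal{Q}$ is a perverse sheaf supported on $\mathcal{Y}$.

The complexes $\cK_m$ and $\mathcal{Q}$ are constant along the flow \eqref{eq:scaling}, which is transverse to $\CC^r\times\{q_0\}$. Hence $\mathcal{Q}$ restricts on $\CC^r\times\{q_0\}$ to the summand of $\mathcal{P}_k$ on which $Z$ acts by $\varepsilon'_m$. Since the flow has positive weights, the cohomology of $\Psi^{\mathrm{un}}\mathcal{Q}$ on $\CC^r$ equals its stalk at the origin. The flow also identifies the Milnor fibre of $q$ at the origin with an arbitrarily large weighted ball in $\CC^r\times\{q_0\}$. We conclude that $H^*(\CC^r,\Psi^{\mathrm{un}}\mathcal{Q})$ is the $\varepsilon_m'$-eigenspace in $H^*(\CC^r,\mathcal{P}_k)$.

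A perverse sheaf supported on $\mathcal{Y}$ has no cohomology in degrees below $-\dim\mathcal{Y}$. The proposition now follows from \eqref{eq:RHL}.
\end{proof}

\begin{remark}
The fact that a connected group acts trivially on cohomology is used here much as in Ng\^o's treatment of endoscopic supports \cite{Ngo}. In our case it is applied to nearby cycles at $q=0$, rather than to $Rf_*\CC$ itself.
\end{remark}

\section{The hyperk\"ahler structure}\label{sec:HK}
Section \ref{subsec:Hitchin} constructs a complete hyperk\"ahler manifold $\cN$, and Section \ref{subsec:orbits} proves an existence and uniqueness result for harmonic metrics. Sections \ref{subsec:I1} and \ref{subsec:I2} then identify $\cN$ with $\cM_G$ and $\cZ_G$, respectively.

\subsection{Hitchin's equations on a cylinder}\label{subsec:Hitchin}
Write $z=e^w$ with $w=x_1+\ii x_2$, and give $\CC^\times$ the flat metric $dx_1^2+dx_2^2$. A \textit{configuration} is a quadruple $A=(A_1,\ldots,A_4)$ of twisted $\fk$-valued functions on $\CC^\times$. It determines the operators
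$$\nabla_1:=\partial_1+A_1,\qquad\nabla_2:=\partial_2+A_2,\qquad\nabla_3:=A_3,\qquad\nabla_4:=A_4.$$
Set $F_{ij}:=[\nabla_i,\nabla_j]$ and $\Phi:=A_3+\ii A_4$. Let $d_A\xi:=([\nabla_i,\xi])_{i=1}^4$ and $\Delta_A:=d_A^*d_A$. Hitchin's equations assert the vanishing of the hyperk\"ahler moment map
$$\mu=(\mu_1,\mu_2,\mu_3):=(F_{12}+F_{34},\ F_{13}+F_{42},\ F_{14}+F_{23}).$$
The operator $D_A:=(d_A^*,d\mu)$ satisfies $D_AD_A^*=\Delta_A$ whenever $\mu(A)=0$. Since $[E,E^\dagger]=0$, we have an $\fa$-valued solution $A^\circ$ defined by
$$A_1^\circ=A_2^\circ=0,\qquad\Phi^\circ:=z^{-1}E^\dagger+\Lambda zE.$$

Let $L^2_k$ be the space of twisted functions whose images under all words of length at most $k$ in the operators $[\nabla_i^\circ,\cdot]$ are square-integrable. Denote its norm by $\|\cdot\|_k$, and the $L^2$ norm by $\|\cdot\|$. The Leibniz rule and the Sobolev inequalities on the cylinder give $L^2_2\subseteq C^0$ and $\|\xi\|_{L^4}^2\leq C\|\xi\|\|\xi\|_1$, along with the usual multiplication theorems in dimension two.

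Decompose $\fg$ into $\fa$ and its root spaces. For each root $\alpha$ of $\fa$, the function $|\alpha(\Phi^\circ)|$ is comparable to $e^{|x_1|}$ for large $|x_1|$, and all derivatives of $\alpha(\Phi^\circ)$ are $O(e^{|x_1|})$. Call a function \textit{rapidly decreasing} if it extends smoothly to the $z$-sphere with zero Taylor series at $0$ and $\infty$. It follows that $\xi$ lies in $L^2_\infty:=\bigcap_kL^2_k$ if and only if its root components are rapidly decreasing and its $\fa$-component lies in every ordinary Sobolev space. We will repeatedly use the following consequence of \eqref{eq:nofixed}:
\begin{equation}\label{eq:modes}
\text{a twisted $\fa$-valued function has no constant Fourier mode in $x_2$.}
\end{equation}

Set $\cC_k:=A^\circ+(L^2_k)^4$. Let $\cG$ (resp.\ $\cG_\CC$) be the group of twisted $K$-valued (resp.\ $G$-valued) functions $g$ with $g-1\in L^2_2$ in a faithful representation.

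\begin{lemma}\label{lem:linear}
Let $A=A^\circ+a\in\cC_1$. The following hold, with $C$ independent of $A$.
\begin{itemize}
\item[(i)] The operator $\Delta_A:L^2_2\to L^2$ is invertible, and $D_A:(L^2_1)^4\to(L^2)^4$ is Fredholm with index independent of $A$.
\item[(ii)] We have $\|v\|_1\leq C\|D_Av\|+C(1+\|a\|\|a\|_1)\|v\|$ for all $v\in(L^2_1)^4$.
\item[(iii)] If $\xi\in L^2_1$ and $u(x_1)$ is the $L^2$ norm of $\xi$ on the circle at $x_1$, then $\sup u\leq C(1+\|a\|)\|d_A\xi\|$.
\end{itemize}
\end{lemma}

\begin{proof}
The operator $\Delta_{A^\circ}$ is $-\partial_1^2-\partial_2^2$ on $\fa$-components and $-\partial_1^2-\partial_2^2+|\alpha(\Phi^\circ)|^2$ on root components. The operator $D_{A^\circ}^*D_{A^\circ}$ differs from it by brackets with derivatives of $\Phi^\circ$, whose value on $v$ is bounded pointwise by $C(|d_{A^\circ}v|+|v|)$. Integration by parts therefore gives
\begin{equation}\label{eq:elliptic}
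\|v\|_{k+1}\leq C_k(\|D_{A^\circ}v\|_k+\|v\|),\qquad\|\xi\|_{k+2}\leq C_k(\|\Delta_{A^\circ}\xi\|_k+\|\xi\|).
\end{equation}
Both operators are invertible on $\fa$-components, by \eqref{eq:modes} and Fourier analysis. On root components the inclusion $L^2_1\subseteq L^2$ is compact. Hence both operators are Fredholm, and the self-adjoint operator $\Delta_{A^\circ}$ has index zero. Passing from $A^\circ$ to $A$ is a compact perturbation. An element of $\ker\Delta_A$ has constant pointwise norm and is square-integrable, so it vanishes. This proves (i).

For (ii), combine \eqref{eq:elliptic} with
$$\|(D_A-D_{A^\circ})v\|\leq C\|a\|_{L^4}\|v\|_{L^4}\leq C\big(\|a\|\|a\|_1\|v\|\|v\|_1\big)^{1/2},$$
and absorb $\|v\|_1$ into the left hand side.

For (iii), consider a circle on which $|x_1|$ is large. By \eqref{eq:modes} and the growth of $\alpha(\Phi^\circ)$, we have $\sup|\xi|^2\leq C\int|d_{A^\circ}\xi|^2dx_2$ on this circle. The same inequality holds for $d_A$, with a larger constant, provided that $\int|a|^2dx_2$ is smaller than a fixed positive number. It thus holds for all $x_1$ outside a set of measure at most $\ell:=C(1+\|a\|^2)$. Every interval of length $\ell+1$ therefore contains a point at which $u\leq C\|d_A\xi\|$. Since $\int|u'|^2dx_1\leq\|d_A\xi\|^2$, the Cauchy--Schwarz inequality completes the proof.
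\end{proof}

Lemma \ref{lem:linear}(i) shows that $\cG$ acts freely on $\cC_1$ with Coulomb slices, and that $0$ is a regular value of $\mu$. The hyperk\"ahler quotient construction \cite[Sections 5 and 6]{Hitchin} therefore makes
$$\cN:=\mu^{-1}(0)/\cG$$
a hyperk\"ahler manifold of pure dimension, with tangent spaces $\ker D_A$ and the $L^2$ metric. The estimates \eqref{eq:elliptic} permit the usual bootstrapping. Thus every point of $\cN$ has a representative in $\cC_\infty$, and any $g\in\cG_\CC$ relating two elements of $\cC_\infty$ satisfies $g-1\in L^2_\infty$.

\begin{lemma}\label{lem:complete}
The metric on $\cN$ is complete.
\end{lemma}

\begin{proof}
Let $A(\tau)=A^\circ+a(\tau)$ be the horizontal lift of a unit-speed path of finite length. Then $\|a\|$ is bounded and $D_A\dot{A}=0$, so Lemma \ref{lem:linear}(ii) gives $\|\dot{a}\|_1\leq C(1+\|a\|_1)$. By Gr\"onwall's inequality, the lift exists along the whole path and converges in $\cC_1$.
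\end{proof}

\subsection{Complex gauge orbits}\label{subsec:orbits}
In the complex structure $I_1$, the group $\cG_\CC$ acts by conjugating the pair $(\nabla_1+\ii\nabla_2,\Phi)$. In the complex structure $I_2$, it acts by conjugating $(\nabla_1+\ii\nabla_3,\nabla_2-\ii\nabla_4)$. The commutators of these pairs are the complex moment maps $\mu_2+\ii\mu_3$ and $\mu_1-\ii\mu_3$, respectively. Fix $l\in\{1,2\}$, and write $\mu_\CC$ for the complex moment map belonging to $I_l$.

\begin{proposition}\label{prop:existence}
Suppose that $A\in\cC_\infty$ satisfies $\mu_\CC(A)=0$, and that $\nu:=\mu_l(A)$ is rapidly decreasing. Then $\cG_\CC\cdot A$ meets $\mu^{-1}(0)$ in exactly one $\cG$-orbit.
\end{proposition}

\begin{proof}
The moment map identities give $d\mu_l(I_ld_A\xi)=\pm\Delta_A\xi$. Consider the ordinary differential equation
$$\dot{A}=I_ld_A\xi,\qquad\xi:=\mp\Delta_A^{-1}\nu$$
on $\cC_1$, with the given configuration as its initial value and $\nu$ held fixed. The right hand side is a smooth vector field by Lemma \ref{lem:linear}(i). The solution $A(\tau)=A^\circ+a(\tau)$ stays in one $\cG_\CC$-orbit, and it satisfies $\mu_\CC=0$ and $\mu_l=(1-\tau)\nu$. We must show that it exists up to $\tau=1$.

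With $u$ as in Lemma \ref{lem:linear}(iii), we have
$$\|d_A\xi\|^2=|\langle\xi,\nu\rangle|\leq C\sup u\leq C(1+\|a\|)\|d_A\xi\|.$$
Hence $\|\dot{a}\|\leq C(1+\|a\|)$. It follows that $\|a\|$, $\|\dot{a}\|$, and $\sup u$ remain bounded for $\tau\leq1$. The non-zero components of $D_A\dot{A}$ are $\pm[\mu_l(A),\xi]$ and $-\nu$, so $\|D_A\dot{A}\|$ is also bounded. Lemma \ref{lem:linear}(ii) now gives $\|\dot{a}\|_1\leq C(1+\|a\|_1)$. The solution therefore has bounded speed in $\cC_1$ and extends to $\tau=1$.

For uniqueness, suppose that $A'$ and $g\cdot A'$ both lie in $\mu^{-1}(0)$. By the polar decomposition, we may assume that $g=e^{\ii\xi}$ with $\xi\in L^2_2$ taking values in $\fk$. Set $A'_\tau:=e^{\ii\tau\xi}\cdot A'$. The function $\tau\mapsto\langle\mu_l(A'_\tau),\xi\rangle$ vanishes at $0$ and $1$, and its derivative is $\|d_{A'_\tau}\xi\|^2$ up to a fixed sign. Hence $\xi=0$.
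\end{proof}

As for any K\"ahler quotient, $(\cN,I_l)$ has holomorphic charts given by the slices
\begin{equation}\label{eq:slice}
\{A+v:\mu_\CC(A+v)=0,\ d_A^*v=d_A^*I_lv=0,\ \|v\|_1\text{ small}\}\subseteq\cC_\infty,\qquad A\in\mu^{-1}(0)\cap\cC_\infty.
\end{equation}
A point of the slice is sent to the nearby solution in its $\cG_\CC$-orbit.

\subsection{The first complex structure}\label{subsec:I1}

\begin{proposition}\label{prop:I1}
There is a biholomorphism $(\cN,I_1)\to\cM_G$.
\end{proposition}

\begin{proof}
Suppose that $A\in\cC_\infty$ satisfies $[\nabla_1+\ii\nabla_2,\Phi]=0$. Near the two ends, $\Phi-\Phi^\circ$ is small and has rapidly decreasing root components. The implicit function theorem provides a rapidly decreasing $\xi$, with values in the sum of the root spaces, such that $\Ad_{\exp\xi}\Phi$ is $\fa$-valued near the ends. Apply this gauge transformation. Since $\Phi$ is regular near the ends, the equation forces $A_1+\ii A_2$ to be $\fa$-valued there as well. By \eqref{eq:modes}, $\partial_1+\ii\partial_2$ is invertible on the $\fa$-valued part of $L^2_\infty$. A further gauge transformation therefore brings $A$ to the following normal form: near the ends, $A_1=A_2=0$ and $\Phi$ is holomorphic and $\fa$-valued. The function $\Phi-\Phi^\circ$ is square-integrable, so it vanishes at $0$ and $\infty$. A normal form thus defines a point of $\cM_G$, and its moment map $\mu_1$ has compact support.

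Conversely, take a point of $\cM_G$. Near $0$ and $\infty$ it has equivariant holomorphic trivializations, compatible with the framings, in which $\Phi$ is $\fa$-valued. The constant terms of $\Phi$ vanish by \eqref{eq:nofixed}. These trivializations extend to a smooth equivariant trivialization over $\CC^\times$, because $G$ is connected and simply connected. Hence every point of $\cM_G$ comes from a normal form.

An element of $\cG_\CC$ relating two normal forms is holomorphic near the ends and tends to $1$, so it is an isomorphism of framed Higgs bundles. Conversely, such an isomorphism normalizes $\fa$ near the ends and equals $1$ at $0$ and $\infty$. It is therefore the exponential of a holomorphic $\fa$-valued function there, and so it lies in $\cG_\CC$.

Proposition \ref{prop:existence} now yields a bijection $\cN\to\cM_G$. The passage to normal form is holomorphic on the slices \eqref{eq:slice}. Our bijection is thus holomorphic, and hence biholomorphic.
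\end{proof}

\subsection{The second complex structure}\label{subsec:I2}
The pair $(\nabla_1+\ii\nabla_3,\nabla_2-\ii\nabla_4)$ defines a $G$-connection $\nabla^A$, which is flat precisely when $\mu_1-\ii\mu_3=0$. We have
$$\nabla^{A^\circ}=d+dQ+dQ^\dagger,\qquad Q:=\tfrac{\ii}{2}\big(\Lambda zE-z^{-1}E^\dagger\big).$$
We conjugate all connections in this subsection by the $K$-valued function $e^{Q-Q^\dagger}$. This preserves $L^2_\infty$ and turns $\nabla^{A^\circ}$ into $d+2dQ$.

\begin{lemma}\label{lem:flatnormal}
Every flat connection $d+2dQ+b$ with $b\in L^2_\infty$ is $\cG_\CC$-equivalent to one for which $b$ is rapidly decreasing. If $g\in\cG_\CC$ relates two connections of the latter kind, then $g-1$ is rapidly decreasing.
\end{lemma}

\begin{proof}
Write $b=b_1dx_1+b_2dx_2$, and indicate $\fa$-components by a superscript. The root components of $b$ are already rapidly decreasing. By \eqref{eq:modes}, $\partial_2$ is invertible on the $\fa$-valued functions in $L^2_\infty$, and also on the rapidly decreasing ones. An $\exp(\fa)$-valued gauge transformation therefore removes $b_2^{\fa}$. Flatness then gives $\partial_2b_1^{\fa}=[b_1,b_2]^{\fa}$, which involves only root components. Hence $b_1^{\fa}$ is rapidly decreasing. For the second assertion, write $g=\exp\xi$ near the ends with $\xi\in L^2_\infty$. Then $\partial_2\xi^{\fa}$ is rapidly decreasing, and so $\xi$ is as well.
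\end{proof}

The connections in Lemma \ref{lem:flatnormal} are classified by Stokes data. We recall the statement, referring to \cite[Section 2]{Boalch02} for meromorphic $G$-connections and to \cite[Section 4]{Boalch01} for the passage to the smooth setting. (One passes to a meromorphic connection by choosing a holomorphic frame for $\bar\partial+b^{0,1}$ near the pole, and returns by Borel's lemma.)

Fix one of the two poles. The \textit{singular directions} of a root $\alpha$ of $\fa$ are the values of $x_2$ along which the leading term of $\alpha(Q)$ is positive. For each non-singular $\theta\in\RR$, there is a unique horizontal frame $\Theta_\theta$ on the $w$-plane such that $\Theta_\theta e^{2Q}\to1$ at the pole, on a sector of opening greater than $\pi$ centred at $\theta$. The convergence is then faster than any power of the local coordinate. As $\theta$ crosses a singular direction, $\Theta_\theta$ is multiplied on the right by a \textit{Stokes factor} in the product of the corresponding root groups. Every collection of Stokes factors occurs, and they determine the germ of the connection up to a unique $g$ with $g-1$ rapidly decreasing. The frames $\Theta_\theta$ vary continuously (resp.\ holomorphically) in continuous (resp.\ holomorphic) families.

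The link between these Stokes data and Steinberg sections is due to Guest--Ho \cite{GuestHo}, and the interpretation of $\cZ_G$ as a wild character variety appears in \cite[Section 1.3]{JY}. We need the following explicit form.

\begin{proposition}\label{prop:I2}
Taking Stokes data defines a biholomorphism $\RH:(\cN,I_2)\to\cZ_G$.
\end{proposition}

\begin{proof}
Since $\alpha(E^\dagger)=\overline{\alpha(E)}$, the singular direction of $\alpha$ at $0$ is $-\pi/2-\arg\alpha(E)$. Its singular direction at $\infty$ is obtained by subtracting $\arg\Lambda$. Replacing $\alpha$ with $\kappa\alpha$ increases both by $2\pi/h$. Fix a non-singular direction $\theta$ at $0$ and a value of $\arg\Lambda$, and use the direction $\theta-\arg\Lambda$ at $\infty$. Denote the corresponding frames by $\Theta^0$ and $\Theta^\infty$.

The roots with singular direction in $(\theta,\theta+\pi)$ at $0$ form a positive system for $\fa$. Those made negative by $\kappa^{-1}$ are the ones with singular direction in $(\theta,\theta+2\pi/h)$. There are $r$ of them, since $\fa$ has $rh$ roots. Thus $\kappa^{-1}$ represents a Weyl group element of length $r$. By \eqref{eq:nofixed}, this element involves every simple reflection. Let $U'$ be the product of the $r$ root groups in question. Then $\Sigma:=\kappa^{-1}U'$ is a Steinberg section \eqref{eq:Steinberg}, and we use it to define $\cZ_G$.

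For a twisted connection, uniqueness of the frames gives
\begin{equation}\label{eq:equivariance}
\Theta_{\theta+2\pi/h}(w+2\pi\ii/h)=\kappa\,\Theta_\theta(w)\,\kappa^{-1}.
\end{equation}
The Stokes factors at $0$ are therefore determined by the element $u_0\in U'$ with $\Theta_\theta=\Theta_{\theta+2\pi/h}u_0$. Conversely, every $u_0\in U'$ extends to a $\kappa$-equivariant collection of Stokes factors, and so comes from a twisted germ. Define $u_\infty\in U'$ in the same way. Then \eqref{eq:equivariance} yields
$$\Theta^0(w+2\pi\ii/h)=\kappa\,\Theta^0(w)\,\kappa^{-1}u_0,\qquad\Theta^\infty(w+2\pi\ii/h)=\kappa\,\Theta^\infty(w)\,\kappa^{-1}u_\infty.$$
Write $\Theta^\infty=\Theta^0g$ with $g\in G$. The elements $\kappa^{-1}u_0$ and $\kappa^{-1}u_\infty$ of $\Sigma$ are conjugate under $g$, so they are equal to a single element $x$. We set $\RH(A):=(g,x)\in\cZ_G$.

If two connections give the same pair $(g,x)$, then the ratio of their frames $\Theta^0$ is a twisted gauge transformation, which differs from $1$ by a rapidly decreasing function. Given any $(g,x)\in\cZ_G$, choose germs at $0$ and $\infty$ with $u_0=u_\infty=\kappa x$ and glue them by $g$. The trivializations near the ends extend equivariantly over $\CC^\times$, as in Proposition \ref{prop:I1}. Hence $\cZ_G$ is the set of equivalence classes of the connections in Lemma \ref{lem:flatnormal}.

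When $b$ is rapidly decreasing, so is $\mu_2$. Proposition \ref{prop:existence} therefore shows that $\RH:\cN\to\cZ_G$ is a bijection. It is holomorphic on the slices \eqref{eq:slice}, and hence biholomorphic.
\end{proof}

\section{The relationship between $\cM_G$ and $\cZ_G$}\label{sec:proof}
We now use Proposition \ref{prop:I1} to identify $\cN$ with $\cM_G$. Section \ref{subsec:twist} compares the actions of $\Gamma$ on $\cM_G$ and $\cZ_G$, and Section \ref{subsec:proof} deduces our main result.

\subsection{Monodromy and the Dehn twist}\label{subsec:twist}

\begin{proposition}\label{prop:twist}
For every $\gamma\in\Gamma$, the maps $\RH\circ\gamma$ and $\gamma^{-1}\circ\RH$ from $\cM_G$ to $\cZ_G$ are homotopic.
\end{proposition}

\begin{proof}
Changing the framing at $\infty$ by $k\in\{\kappa^{-1}\}\cup Z$ is implemented on configurations by a gauge transformation $\widetilde{k}(x_1)\in K\cap T$ that equals $1$ near $0$ and $k$ near $\infty$. It replaces $\Theta^0$ with $\widetilde{k}\Theta^0$, and each frame $\Theta_\theta$ at $\infty$ with $\widetilde{k}\Theta_\theta k^{-1}$. For $k=\zeta\in Z$, the effect is to replace $(g,x)$ with $(g\zeta^{-1},x)$. This proves the proposition for $\gamma\in Z$.

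It remains to treat $\gamma=(1,1)$. For real $s$, the flow \eqref{eq:scaling} rotates the cylinder and multiplies $\Phi$ by a unit complex number. It carries a solution $A$ to a solution $A^s$ for the parameter $e^{2\pi\ii s/h}\Lambda$. Form the Stokes data of $A^s$ using the direction $\theta_s:=\theta-\arg\Lambda-2\pi s/h$ at $\infty$. This gives a homotopy $\RH_s:\cN\to\cZ_G$, $0\leq s\leq1$, with $\RH_0=\RH$.

Let $\RH_1(A)=(g,x)$. The point $\gamma\cdot A$ is obtained from $A^1$ by changing the framing at $\infty$ by $\kappa^{-1}$. This does not affect $x$, and the frames of $\gamma\cdot A$ satisfy $\Theta_{\theta_1}=\Theta^0g\kappa$. On the other hand, \eqref{eq:equivariance} gives
$$\Theta_{\theta_1}=\Theta_{\theta_0}\kappa^{-1}u_\infty\kappa=\Theta^\infty x\kappa.$$
Hence $\Theta^\infty=\Theta^0gx^{-1}$. We conclude that $\RH\circ\gamma=\gamma^{-1}\circ\RH_1$, as required.
\end{proof}

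\subsection{Proof of Theorem \ref{thm:main}}\label{subsec:proof}

\begin{proposition}\label{prop:sc}
Theorem \ref{thm:main} holds if $G$ is simple and simply connected.
\end{proposition}

\begin{proof}
Part (i) follows from Lemma \ref{lem:complete} and Propositions \ref{prop:I1} and \ref{prop:I2}. Use $\RH^*$ to transport the weight filtration to $H^*(\cM_G)$. By Proposition \ref{prop:twist}, both $\sP_\bullet$ and $\sW_\bullet$ are preserved by $\Gamma$. It thus suffices to compare them on the eigenspace $H_\varepsilon\subseteq H^*(\cM_G)$ of each character $\varepsilon$.

Define $n(\varepsilon)$ and $n'(\varepsilon)$ by $n(\varepsilon_m^{-1}):=n(m)$ and $n'(\varepsilon_m'):=n(m)$. Suppose that $n(\varepsilon)\geq0$, and set $k:=r-n(\varepsilon)$. By Propositions \ref{prop:Betti} and \ref{prop:twist}, $H_\varepsilon$ consists of one line in each of the degrees $2k,2k+2,\ldots,2r$. Let $\tau$ span the line in degree $2k$, and let $p$ be the least integer with $\tau\in\sP_p$. Proposition \ref{prop:bound} gives
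\begin{equation}\label{eq:upper}
p\leq2k-r+n'(\varepsilon)=k+n'(\varepsilon)-n(\varepsilon).
\end{equation}
Since $\Gamma$ acts on $\cM_G$ through a finite group, we may choose a $\Gamma$-invariant $f$-ample class $\eta$. If $p<k$, then \eqref{eq:RHL} shows $\eta^{r-p}\tau$ to be a non-zero element of $H_\varepsilon$ of degree greater than $2r$. This is impossible, so $p\geq k$.

It now follows from \eqref{eq:upper} that $n'(\varepsilon)\geq n(\varepsilon)$. This inequality holds trivially when $n(\varepsilon)=-1$. Since $m\mapsto\varepsilon_m^{-1}$ and $m\mapsto\varepsilon_m'$ are both bijections, we also have
$$\sum_\varepsilon\big(n'(\varepsilon)+1\big)=\sum_{m\in\Xi}\big(n(m)+1\big)=\sum_\varepsilon\big(n(\varepsilon)+1\big)<\infty.$$
We conclude that $n'(\varepsilon)=n(\varepsilon)$ for all $\varepsilon$. Hence $p=k$.

By \eqref{eq:RHL}, $\eta^{r-k}\tau$ has non-zero image in $\Gr^{\sP}_{2r-k}$. Thus $\eta^j\tau$ has non-zero image in $\Gr^{\sP}_{k+2j}$ for $0\leq j\leq r-k$. This class spans $H_\varepsilon$ in degree $2k+2j$, where the weight is $2(k+2j)$ by Proposition \ref{prop:Betti}. Therefore $\sP_i=\sW_{2i}=\sW_{2i+1}$ on $H_\varepsilon$ for every $i$. Both filtrations are defined over $\QQ$, so (ii) follows. Summing over $\varepsilon$ gives (iii).
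\end{proof}

We can now treat an arbitrary connected semisimple group. If $G$ is simply connected, then $\cM_G$, $f$, and $\cZ_G$ are products over the simple factors. Both filtrations satisfy the K\"unneth formula, so (i) and (ii) follow from Proposition \ref{prop:sc}.

In general, write $G=G^{\mathrm{sc}}/Z'$ with $Z'$ central. The neutral component $\cM_G^\circ$ consists of the objects whose bundle lifts to $G^{\mathrm{sc}}$. Two lifts of such an object differ by changing the framing at $\infty$ by an element of $Z'$. Hence $\cM_G^\circ=\cM_{G^{\mathrm{sc}}}/Z'$, while \eqref{eq:Z} gives $\cZ_G=\cZ_{G^{\mathrm{sc}}}/Z'$. The first paragraph of the proof of Proposition \ref{prop:twist} shows that $Z'$ acts on $\cM_{G^{\mathrm{sc}}}$ by $K$-valued gauge transformations, which preserve the hyperk\"ahler structure. It also shows that $\RH$ carries this action to the free action $(g,x)\mapsto(g\zeta^{-1},x)$. The complete metric and the map $\RH$ therefore descend, proving (i).

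The cohomology of each quotient is the space of $Z'$-invariants, with the induced filtration. This proves (ii). Finally, suppose that $G$ is simple. The character $\varepsilon_m$ is trivial on $Z'$ precisely when $m\in\Xi_G$, and (iii) follows. \qed

\begin{thebibliography}{99}

\bibitem{AbeCrooks} H. Abe and P. Crooks, Hessenberg varieties, Slodowy slices, and integrable systems, \textit{Math. Z.} 291 (2019).

\bibitem{BalajiSeshadri} V. Balaji and C. S. Seshadri, Moduli of parahoric $\mathcal{G}$-torsors on a compact Riemann surface, \textit{J. Algebraic Geom.} 24 (2015).

\bibitem{Balibanu} A. B\u{a}libanu, The partial compactification of the universal centralizer, \textit{Selecta Math.} 29 (2023).

\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, Faisceaux pervers, \textit{Ast\'erisque} 100 (1982).

\bibitem{BBAMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, and Z. Yun, Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers, preprint (2022).

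\bibitem{BFM} R. Bezrukavnikov, M. Finkelberg, and I. Mirkovi\'c, Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices, \textit{Compos. Math.} 141 (2005).

\bibitem{BiquardBoalch} O. Biquard and P. Boalch, Wild non-abelian Hodge theory on curves, \textit{Compos. Math.} 140 (2004).

\bibitem{Boalch01} P. Boalch, Symplectic manifolds and isomonodromic deformations, \textit{Adv. Math.} 163 (2001).

\bibitem{Boalch02} P. Boalch, $G$-bundles, isomonodromy, and quantum Weyl groups, \textit{Int. Math. Res. Not.} (2002), no. 22.

\bibitem{Bourbaki} N. Bourbaki, \textit{Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, 1968.

\bibitem{Crooks} P. Crooks, Kostant--Toda lattices and the universal centralizer, \textit{J. Geom. Phys.} 150 (2020).

\bibitem{dCHM} M. A. de Cataldo, T. Hausel, and L. Migliorini, Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$, \textit{Ann. of Math.} 175 (2012).

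\bibitem{Faltings} G. Faltings, Stable $G$-bundles and projective connections, \textit{J. Algebraic Geom.} 2 (1993).

\bibitem{GuestHo} M. A. Guest and N.-K. Ho, Kostant, Steinberg, and the Stokes matrices of the tt*-Toda equations, \textit{Selecta Math.} 25 (2019).

\bibitem{HMMS} T. Hausel, A. Mellit, A. Minets, and O. Schiffmann, $P=W$ via $\mathcal{H}_2$, arXiv:2209.05429.

\bibitem{Hitchin} N. J. Hitchin, The self-duality equations on a Riemann surface, \textit{Proc. London Math. Soc.} 55 (1987).

\bibitem{Jin} X. Jin, Cohomology of the universal centralizers I: the adjoint group case, arXiv:2411.09041.

\bibitem{JY} X. Jin and Z. Yun, Mirror symmetry of the affine Toda systems, arXiv:2605.21159.

\bibitem{Kostant59} B. Kostant, The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group, \textit{Amer. J. Math.} 81 (1959).

\bibitem{KostantWhittaker} B. Kostant, On Whittaker vectors and representation theory, \textit{Invent. Math.} 48 (1978).

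\bibitem{KostantSolution} B. Kostant, The solution to a generalized Toda lattice and representation theory, \textit{Adv. Math.} 34 (1979).

\bibitem{Lusztig} G. Lusztig, Coxeter orbits and eigenspaces of Frobenius, \textit{Invent. Math.} 38 (1976).

\bibitem{MaulikShen} D. Maulik and J. Shen, The $P=W$ conjecture for $\mathrm{GL}_n$, \textit{Ann. of Math.} 200 (2024).

\bibitem{Ngo} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, \textit{Publ. Math. IH\'ES} 111 (2010).

\bibitem{Saito} M. Saito, Mixed Hodge modules, \textit{Publ. Res. Inst. Math. Sci.} 26 (1990).

\bibitem{Steinberg} R. Steinberg, Regular elements of semisimple algebraic groups, \textit{Publ. Math. IH\'ES} 25 (1965).

\bibitem{Su} T. Su, The $P=W$ conjecture for reductive groups, arXiv:2611.39492.

\bibitem{Szabo} S. Szab\'o, Perversity equals weight for Painlev\'e spaces, \textit{Adv. Math.} 383 (2021).

\end{thebibliography}

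\end{document}
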